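\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\fit}{\mathrm{fit}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\Filter}{\textsc{Filter}}

\title{Online Load Balancing with Arbitrary Norms\\ and Subadditive Costs in Random Order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Competitive algorithms for online convex problems rely on structure in the objective, such as monotone gradients, symmetry or a supermodular approximation. We show that when the requests arrive in random order, \emph{subadditivity alone} is enough.

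Suppose each of $n$ jobs has $K$ options, one of which must be chosen on arrival, and the cost is an arbitrary monotone subadditive function of the choices. We prove that there is always a $\mathrm{polylog}(nK)$-competitive algorithm in the random-order model. For load balancing on $m$ unrelated machines we obtain the ratio $O(\log^5 m)$ for \textbf{every} monotone norm, with no additive error and no assumption on the job sizes. We also obtain a purely multiplicative guarantee for online convex programming with costs of bounded growth, without monotone gradients.

In adversarial order the ratio can be $\Omega(n)$ even for $K=2$, and in random order a nearly logarithmic dependence on $K$ is necessary. Our integral algorithm comes from the minimax theorem and is not efficient. For fractional load balancing we give an explicit algorithm that solves polynomially many convex programs.
\end{abstract}

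\section{Introduction}

In \emph{online convex programming}, each arriving job offers a set $V_t\subseteq\R^m_+$ of load vectors. The algorithm picks $v_t\in V_t$ at once, and in the end pays $\psi(\sum_t v_t)$ for a known convex function $\psi$. When $\psi$ is a norm this is (generalized) load balancing. Which objectives can be minimized online?

The known answers need structure. Logarithmic ratios for $\ell_p$-norms are classical~\cite{AAG95}, and the primal-dual method extends to functions with non-decreasing gradients~\cite{ABC16}. Under this assumption, Molinaro~\cite{Mol21} treated stochastic inputs, adversarial inputs and their mixtures with one algorithm, and noted that little was known even for purely stochastic inputs. Kesselheim, Molinaro and Singla~\cite{KMS23} then asked how to handle general monotone norms. Polylogarithmic ratios are now known for symmetric norms~\cite{KMS23}, for norms with a good supermodular approximation~\cite{KMS24,KMPS26}, and for shallow compositions of symmetric norms~\cite{KMPS25}. In random order, general convex objectives can be handled up to an additive regret~\cite{AD15}, which is informative only when single jobs are negligible. To our knowledge, no subpolynomial competitive ratio was known for general monotone norms, even for i.i.d.\ jobs.

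We show that in the random-order model, and hence for i.i.d.\ jobs from an unknown distribution, none of this structure is needed. Even convexity can be replaced by subadditivity.

\subsection{Our results}

In the \emph{random-order model}, an adversary fixes $n$ jobs, which then arrive in uniformly random order. We compare with the offline optimum $\OPT$. Our algorithms know the cost function, but not $n$. Throughout, $n,m,K\ge2$.

\paragraph{Online Convex Programming.} Suppose that $|V_t|\le K$ for all $t$. Scheduling on unrelated machines is a special case with $K=m$.

\begin{thm}\label{thm:norm}
Consider online convex programming in random order with at most $K$ options per job.
\begin{enumerate}
\item[a)] If $\psi$ is any monotone norm on $\R^m$, there is an algorithm with expected cost at most
\[O\big(\log^3 m\,(\log m+\log^2K)\big)\cdot\OPT.\]
\item[b)] Let $p\ge1$. If $\psi$ is convex and non-decreasing, $\psi(0)=0$, and $\psi(\gamma u)\le\gamma^p\psi(u)$ for all $u\in\R^m_+$ and $\gamma\ge1$, there is an algorithm with expected cost at most $\big(O(p^4\log^6(nK))\big)^p\cdot\OPT$.
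\end{enumerate}
\end{thm}

The ratio in (a) must grow with $m$: Im et al.~\cite{IKLPP24} proved an $\Omega(\sqrt{\log m})$ lower bound for the makespan. Part (b) can be compared with the i.i.d.\ guarantee of~\cite{Mol21}. That guarantee has the better factor $O(1)^p$ and no dependence on $K$, but it needs monotone gradients, loads in $[0,1]^m$ and an additive term proportional to $\psi(p\mathbf 1)$.

\paragraph{Online Subadditive Minimization.} Theorem~\ref{thm:norm} follows from a statement that involves no vectors. Let $\J$ be a countable universe of jobs, each with options $1,\dots,K$. An \emph{assignment} is a pair $(j,k)\in\J\times[K]$. The cost is a function $f$ on finite sets of assignments with $f(\emptyset)=0$ that is monotone and \emph{subadditive}: $f(A\cup A')\le f(A)+f(A')$. Distinct jobs arrive, the algorithm picks an option for each, and it pays $f$ of the resulting set.

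We call $f$ \emph{fractionally subadditive} if $f(A)\le\sum_iw_if(A_i)$ whenever the weights $w_i\ge0$ cover each element of $A$ with total weight at least $1$. A monotone norm of the total load has this property. The following is our main result.

\begin{thm}\label{thm:main}
For every monotone subadditive $f$ and every $p\ge1$, there is a randomized online algorithm whose cost on any $n$ jobs in random order satisfies
\[(\E\,\mathrm{cost}^p)^{1/p}\le O\big(p^4\log^4n\,(\log n+\log^2K)\big)\cdot\OPT.\]
If $f$ is fractionally subadditive, $\log^4n$ can be replaced by $\log^3n$.
\end{thm}

This covers set cover with any monotone subadditive cost on the sets; for linear costs, Gupta et al.~\cite{GKL21} obtain a logarithmic ratio. It also covers network design with subadditive costs and $K$ candidate paths per demand, and the generalized scheduling problem of~\cite{KMPS25} with arbitrary monotone inner and outer norms. It is a minimization counterpart of the results of Rubinstein and Singla~\cite{Rub16,RS17} for downward-closed constraints and subadditive rewards.

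The algorithm changes its behavior only $O(\log n)$ times. In between, the option of a job is a function of that job alone.

\begin{thm}\label{thm:map}
Let $f,p$ be as above and $N\ge1$. There is a procedure that, given a uniformly random half of an unknown set $U$ of $2N$ jobs, outputs a random map $\sigma:\J\to[K]$ with
\[\big(\E\, f(\{(j,\sigma(j)):j\in U\})^p\big)^{1/p}\le O\big(p^4\log^3(2N)\,(\log (2N)+\log^2K)\big)\cdot\OPT(U).\]
If $f$ is fractionally subadditive, $\log^3(2N)$ can be replaced by $\log^2(2N)$.
\end{thm}

So once a sample is available, the other jobs may come in adversarial order. Grandoni et al.~\cite{GGL08} constructed such \emph{universal} maps for set cover under a known distribution.

\paragraph{Fractional Load Balancing.} When jobs can be split among their options, the algorithm becomes explicit.

\begin{thm}\label{thm:frac}
For every monotone norm, fractional load balancing in random order has an algorithm that is $O(\log^4(nK))$-competitive against the fractional optimum. It solves $\mathrm{poly}(n,\log K)$ convex programs, each of which minimizes the norm or maximizes entropy subject to a bound on the norm.
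\end{thm}

\paragraph{Limitations.} Appendix~\ref{app:lower} shows that in adversarial order the ratio can be $n/2$ for a norm with $K=2$. It also gives an $\Omega(\log K/\log\log K)$ lower bound in random order. We do not determine the right powers of the logarithms, and we do not treat the mixed model of~\cite{Mol21}.

Theorems~\ref{thm:norm}--\ref{thm:map} make no claim about running time. This is to be expected, since already for sums of $\ell_\infty$-norms the offline problem contains \textsc{Min-Rep}, which is quasi-NP-hard to approximate within any polylogarithmic factor~\cite{Kor01}.

\paragraph{Techniques.} A general norm is a maximum of exponentially many linear functions, so we cannot afford to learn its dual vectors. Instead we show that the algorithm's choices can be covered, in hindsight, by a few sets of cost at most $\OPT$.

We first learn a rule that treats jobs independently, such that a \emph{constant fraction} of its choices on a random batch fit in one cheap set. The optimal choices for different jobs may be strongly correlated, but they become nearly independent once we condition on some of them. This is the pinning argument of~\cite{Mon08,BRS11}, which we combine with Marton's coupling~\cite{Mar86} and sample compression~\cite{LW86}. Conditioning needs a prior, and we obtain one from the minimax theorem, as Kesselheim et al.~\cite{KMPS26} do for adversarial arrivals.

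The main difficulty is that the remaining choices may be very expensive. We therefore score each choice by its probability of belonging to the cheap part of a random batch, in the spirit of contention resolution~\cite{CVZ14}, and keep only those with a high estimated score. The key point is that the frequency with which a choice is covered, over all batches drawn from the \emph{actual} input, is a $U$-statistic. It concentrates well enough that \emph{every} kept choice is covered. Rejected jobs are passed to a newly learned rule, as in boosting by filtering~\cite{Sch90}.

\section{Preliminaries}

For a finite set $S$ of jobs, $\OPT(S)$ is the least cost of assigning all of them; it is monotone in $S$. When $f$ or $\OPT$ is applied to a tuple, we mean the set of its entries, so repetitions count once. The \emph{cheapest option} of a job $j$ is one attaining $\OPT(\{j\})$. We write $\kappa:=\lceil\ln K\rceil$.

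\paragraph{Concentration.} Part (a) below is from~\cite[Section 5a]{Hoe63}. Part (b) is the bounded differences inequality combined with the sub-Gaussian maximal inequality, see~\cite{BLM13}. Part (c) is Markov's inequality applied to $e^X$ and $e^{-X}$.

\begin{lemma}\label{lem:conc}
\begin{enumerate}
\item[a)] Let $\phi$ be a symmetric function of $d\ge 1$ arguments with values in $[0,1]$. Let $\bar\phi$ be its average over all $d$-subsets of $u\ge d$ i.i.d.\ variables. Then each of the events $\bar\phi\ge\E\bar\phi+\varepsilon$ and $\bar\phi\le\E\bar\phi-\varepsilon$ has probability at most $\exp(-2\lfloor u/d\rfloor\varepsilon^2)$.
\item[b)] Let $F_1,\dots,F_a$ be functions of $u$ independent variables, each changing by at most $1/u$ when one variable changes. Then $\E\max_i(F_i-\E F_i)\le\sqrt{\ln a/(2u)}$.
\item[c)] If $X$ is binomial with mean $\mu$, each of the events $X\ge2\mu+L$ and $X\le\mu/2-L$ has probability at most $e^{-L}$.
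\end{enumerate}
\end{lemma}

\paragraph{Entropy.} Entropy $H$ and relative entropy $\KL$ are in nats. By Pinsker's inequality, the total variation distance between $P$ and $Q$ is at most $\sqrt{\KL(P\|Q)/2}$.

\section{Online Subadditive Minimization}\label{sec:main}

In this section we prove Theorems~\ref{thm:main} and~\ref{thm:map}. Until Section~\ref{sec:conclude} we assume that $\J$ is finite.

A \emph{filter} is a randomized map that, given a job, either \emph{accepts} it and picks an option, or rejects it. Each use has independent coins. We will learn, from $s$ samples, a filter that accepts a constant fraction of the jobs and pays $\mathrm{polylog}\cdot\OPT$ on about $s$ new ones. Logarithmically many filters in a row then serve every job. Later filters see few samples, but they also see proportionally few new jobs, so all filters obey the same cost bound.

We state the guarantee of the learning procedure now and prove it in Section~\ref{sec:filter}. For an integer $L\ge1$, let $M:=L+20000\kappa^2$. Let $\lambda:=1$ if $f$ is fractionally subadditive, and $\lambda:=L$ otherwise.

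\begin{thm}[Guarantee of \Filter]\label{thm:filter}
There is a randomized procedure \Filter{} that turns $s\ge0$ jobs into a filter with the following properties. Suppose the jobs are i.i.d.\ from a distribution $\D$, and let $\OPT_\D$ be the optimum of the support of $\D$.
\begin{enumerate}
\item (Progress) A fresh job from $\D$ is accepted with probability at least $1/4$.
\item (One job) Any assignment that the filter makes to a job in the support costs at most $\OPT_\D$.
\item (Many jobs) With probability at least $1-2ue^{-L/128}$, the assignments made to $u$ fresh i.i.d.\ jobs from $\D$ together cost at most
\[O\Big(\lambda\Big(L+\frac{uM}{s+M}\Big)\Big)\cdot\OPT_\D.\]
\end{enumerate}
The probabilities include the randomness of the $s$ samples.
\end{thm}

The procedure for Theorem~\ref{thm:map} is Algorithm~\ref{alg:map}, with $L:=\lceil768\,p\ln(2N)\rceil$.

\begin{algorithm}[H]
\caption{Learning a map from a random half of $U$}\label{alg:map}
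\begin{algorithmic}[1]
\State If $N<L$, map every job to its cheapest option and stop.
\State Shuffle the $N$ given jobs and make $N$ \emph{draws} as follows. If $d$ distinct jobs have been drawn, repeat a uniformly random one of them with probability $d/(2N)$, and otherwise take the next unused job.
\State Split the draws into $L$ blocks of size $\lfloor N/L\rfloor$, discarding the rest.
\For{$i=1,\dots,L$}
\State Obtain filter $i$ by running \Filter{} on the draws of block $i$ that filters $1,\dots,i-1$ reject.
\EndFor
\State The \emph{cascade} gives a job the option picked by the first filter that accepts it, or its cheapest option if all reject. Define $\sigma$ by running the cascade once on each job of $\J$.
\end{algorithmic}
\end{algorithm}

The next unused job is uniform among the $2N-d$ jobs of $U$ not yet drawn. Hence the draws are i.i.d.\ uniform on $U$.

\subsection{Cost of the cascade on independent jobs}

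\begin{lemma}\label{lem:cascade}
Let $N\ge L$, and run the cascade on $4N$ fresh uniform draws from $U$. With probability at least $1-14N^2e^{-L/128}$, the cost is $O(\lambda L^2M)\cdot\OPT(U)$.
\end{lemma}

\begin{proof}
Condition on filters $1,\dots,i-1$. Let $\rho_i$ be the probability that they all reject a uniform job, and let $\D_i$ be the law of the job given this event. (If $\rho_i=0$, filter $i$ is never used.) Let $s_i$ and $u_i$ count the draws of block $i$ and the fresh draws that reach filter $i$. Given $s_i$ and $u_i$, these draws are i.i.d.\ from $\D_i$, so Theorem~\ref{thm:filter} applies, with $\OPT_{\D_i}\le\OPT(U)$.

By Item 1, $\E\rho_{i+1}\le\frac34\E\rho_i$. So the probability that some fresh draw is rejected by all filters is at most $4N(3/4)^L$.

The counts are binomial: $s_i$ has mean at least $N\rho_i/(2L)$, and $u_i$ has mean $4N\rho_i$. By Lemma~\ref{lem:conc}(c), except with probability $2e^{-L}$ we have $N\rho_i\le4L(s_i+L)$ and
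\[u_i\le8N\rho_i+L\le33L(s_i+M).\]
Then Item 3 bounds the cost of filter $i$ by $O(\lambda LM)\cdot\OPT(U)$, except with probability $8Ne^{-L/128}$. We add over the $L$ filters using subadditivity. Since $L\le N$, the failure probabilities sum to at most $(4N+2N+8N^2)e^{-L/128}$.
\end{proof}

\subsection{From independent jobs to the whole set}

\begin{proof}[Proof of Theorem~\ref{thm:map} for finite $\J$]
By Item 2 of Theorem~\ref{thm:filter}, the cost of $\sigma$ on $U$ is always at most $2N\cdot\OPT(U)$. This settles the case $N<L$, so let $N\ge L$.

Split $U$ into two uniformly random halves, independently of everything else. Given the filters, each half with its options has the law of the first $N$ distinct jobs in a fresh i.i.d.\ sequence, with the options that the cascade gives to their first occurrences. Until $N$ distinct jobs have appeared, each draw is new with probability at least $1/2$. So $4N$ draws contain them all, except with probability $e^{-N/2}\le e^{-L/128}$.

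Apply Lemma~\ref{lem:cascade} and monotonicity to each half. The cost of $\sigma$ on $U$ is then $O(\lambda L^2M)\cdot\OPT(U)$, except with probability
\[30N^2e^{-L/128}\le(2N)^{5-6p}\le(2N)^{-p}.\]
The exceptional event adds at most $\OPT(U)^p$ to the $p$th moment. Substituting the values of $\lambda$, $L$ and $M$ gives the theorem.
\end{proof}

\subsection{Concluding the proof of Theorem~\ref{thm:main}}\label{sec:conclude}

\paragraph{Countable universes.} A procedure for Theorem~\ref{thm:map} assigns to each of countably many inputs a probability measure on the compact metrizable space $[K]^\J$. Exhaust $\J$ by finite universes, and extend the procedure for each of them arbitrarily to $\J$. Along a diagonal subsequence, the measures converge weakly for every input. The cost on a fixed $U$ depends on finitely many coordinates of $\sigma$, so the bound passes to the limit. This proves Theorem~\ref{thm:map}.

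\paragraph{The online algorithm.} The first two jobs get their cheapest options. For $N=1,2,4,\dots$, learn a map from the first $N$ jobs and use it on the two \emph{groups} of positions $2N+1,\dots,3N$ and $3N+1,\dots,4N$.

Fix a non-empty group, say with $a\le N$ jobs; then $n>2N$. The first $N$ jobs followed by this group have the same law as the first $N+a$ jobs. Now condition on the set $U$ of the first $2N$ jobs. The first $N$ jobs form a random half of $U$, and $\OPT(U)\le\OPT$. So the cost of the group obeys the bound of Theorem~\ref{thm:map}, with $\OPT$ in place of $\OPT(U)$. There are $O(\log n)$ groups, and Theorem~\ref{thm:main} follows from subadditivity and Minkowski's inequality. \qed

\medskip
Theorem~\ref{thm:norm} is derived from this in Appendix~\ref{app:norm}.

\section{Learning algorithm \Filter}\label{sec:filter}

We now describe \Filter{} and prove Theorem~\ref{thm:filter}. A \emph{rule} $q$ gives each job $j$ a distribution $q(\cdot\mid j)$ on $[K]$. We write $\D\otimes q$ for the law of $(j,k)$ when $j\sim\D$ and $k\sim q(\cdot\mid j)$. Fix a batch size $b\ge1$. For a budget $B\ge0$ and assignments $z=(z_1,\dots,z_b)$, let
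\[\fit_B(z):=\frac1b\max\{|I|:I\subseteq[b],\ f(z_I)\le B\},\qquad
\val(\D,q,B):=\E_{z\sim(\D\otimes q)^b}\,\fit_B(z).\]
Since $f$ is monotone, changing one entry of $z$ changes $\fit_B(z)$ by at most $1/b$.

\subsection{A rule that is good on average}

\begin{lemma}\label{lem:weak}
There is a randomized learner that maps $20000\kappa^2b$ jobs to a rule $q$ and a budget $B$ as follows. For every $\D$, if the jobs are i.i.d.\ from $\D$, then $B\le\OPT_\D$ and $\E\,\val(\D,q,B)\ge1/2$.
\end{lemma}

\begin{proof}
Let $t:=1152\kappa^2b$. We use $17$ blocks of $t$ jobs. The budget $B$ is the optimum of the union of the first $16$ blocks, so $B\le\OPT_\D$. Let $X=(X_1,\dots,X_t)$ be the last block. If $\OPT(X)>B$, then $X$ has a strictly larger optimum than each other block. By symmetry,
\begin{equation}\label{eq:budget}
\Pr[\OPT(X)>B]\le1/16.
\end{equation}

\emph{Passing to a prior.} A deterministic learner is a map from the finitely many possible samples to rules. These maps form a compact set, as do the distributions $\D$, and $\E\,\val$ is a polynomial in the pair. By the minimax theorem for continuous games~\cite{Gli52}, it suffices to fix a prior on $\D$ and find a learner that achieves $1/2$ on average. From now on $\D$ is drawn from this prior.

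\emph{Pinning.} Take an optimal solution for the set $\{X_1,\dots,X_t\}$, chosen as a function of that set. Let $Y_i$ be the option it gives to $X_i$, and let $Z_i:=(X_i,Y_i)$. Given $B$, the sequence $(Z_i)$ is exchangeable. So for an index $i$ and a set $A$ of $r$ other indices,
\[h(r):=H(Y_i\mid X_i,Z_A,B)\]
depends only on $r$. It is non-increasing and lies in $[0,\kappa]$. Hence some multiple $r<128\kappa b$ of $b$, determined by the prior, satisfies
\[h(r)-h(r+b)\le1/128.\]
The learner computes $Z_{\le r}=(Z_1,\dots,Z_r)$ and outputs
\[q(k\mid j):=\Pr[Y_{r+1}=k\mid X_{r+1}=j,\ Z_{\le r},\ B].\]
We take $q(\cdot\mid j)$ uniform when the conditioning event is null. Note that the jobs after the $r$th influence $q$ only through the $r$ options $Y_{\le r}$.

\emph{The rule fits the sample.} For $i>r$, draw $Y_i'\sim q(\cdot\mid X_i)$ with independent coins. We claim that
\begin{equation}\label{eq:insample}
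\E\,\fit_B\big((X_i,Y'_i)_{r<i\le r+b}\big)\ge7/8.
\end{equation}
Let $W:=(B,Z_{\le r},X_{r+1},\dots,X_{r+b})$. For $r<i\le r+b$, let $P_i$ be the law of $Y_i$ given $W,Y_{r+1},\dots,Y_{i-1}$. By exchangeability, $q(\cdot\mid X_i)$ is the law of $Y_i$ given only $X_i,Z_{\le r},B$. Therefore
\[\E\,\KL\big(P_i\,\|\,q(\cdot\mid X_i)\big)=h(r)-H(Y_i\mid W,Y_{r+1},\dots,Y_{i-1})\le h(r)-h(r+b-1)\le\frac1{128}.\]
By Pinsker's and Jensen's inequalities, the expected total variation distance between $P_i$ and $q(\cdot\mid X_i)$ is at most $1/16$.

Given $W$, generate pairs $(\tilde Y_i,\tilde Y'_i)$ for $i=r+1,\dots,r+b$ in order. Each pair is a maximal coupling of $P_i$, evaluated at the earlier $\tilde Y$'s, with $q(\cdot\mid X_i)$. On these indices, $(W,\tilde Y)$ has the law of $(W,Y)$, and $(W,\tilde Y')$ has the law of $(W,Y')$. Moreover, $\Pr[\tilde Y_i\ne\tilde Y'_i]\le1/16$. By~\eqref{eq:budget}, the assignments $(X_i,\tilde Y_i)$ together cost at most $B$ with probability at least $15/16$. When they do, the fit of $(X_i,\tilde Y'_i)_i$ is at least the fraction of indices with $\tilde Y_i=\tilde Y'_i$. This proves~\eqref{eq:insample}.

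\emph{The rule fits fresh jobs.} Let $g:=1024\kappa^2$, so that $r+gb\le t$. Let $F$ be the average of $\fit_B$ over the $g$ consecutive batches of pairs $(X_i,Y_i')$ after index $r$. By exchangeability and~\eqref{eq:insample}, $\E F\ge7/8$.

Condition on $\D$, $B$ and $X_1,\dots,X_r$. For $y\in[K]^r$, let $q_y$ and $F_y$ be the rule and the average obtained with $y$ in place of $Y_{\le r}$. We draw the option of $X_i$ using one uniform random number $\omega_i$, shared by all $y$. Each $F_y$ is a function of $gb$ independent pairs $(X_i,\omega_i)$, has differences at most $1/(gb)$, and has mean $\val(\D,q_y,B)$. Since $(q,F)$ is one of the pairs $(q_y,F_y)$, Lemma~\ref{lem:conc}(b) gives
\[\E\big[F-\val(\D,q,B)\big]\le\sqrt{\frac{r\ln K}{2gb}}\le\frac14.\]
Thus $\E\,\val(\D,q,B)\ge5/8$.
\end{proof}

\subsection{Keeping only the choices that can be covered}\label{sec:cover}

If $s<M$, \Filter{} accepts every job with its cheapest option. Items 1 and 2 are immediate, and Item 3 holds because $u\le2uM/(s+M)$. So let $s\ge M$, and set
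\[b:=\lfloor s/M\rfloor\ge\frac{s+M}{4M}.\]

Given a budget $B$, the \emph{selector} maps a batch $z=(z_1,\dots,z_b)$ to a uniformly random set $I$ of maximum size with $f(z_I)\le B$. Let $\phi(z_1;z_2,\dots,z_b)$ be the probability that $1\in I$. It is symmetric in $z_2,\dots,z_b$.

\begin{algorithm}[H]
\caption{\Filter, for $s\ge M$}
\begin{algorithmic}[1]
\State (Learn) Use $20000\kappa^2b$ samples to obtain $q$ and $B$ from Lemma~\ref{lem:weak}.
\State (Test) Give $L(b-1)$ further samples independent options from $q$, and split them into tuples $T_1,\dots,T_L$ of length $b-1$. Define $\hat\mu(z):=\frac1L\sum_l\phi(z;T_l)$.
\State (Output) On job $j$, the filter draws $k\sim q(\cdot\mid j)$. It accepts with option $k$ if $\hat\mu(j,k)\ge1/4$.
\end{algorithmic}
\end{algorithm}

Given $q$ and $B$, the \emph{score} of an assignment $z$ is $\mu(z):=\E\,\phi(z;T_1)$. By symmetry, the mean score of $Z\sim\D\otimes q$ is $\val(\D,q,B)$.

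\paragraph{Item 1: Progress.} For a fresh $Z\sim\D\otimes q$ we have $\hat\mu(Z)\le\frac14+\mathbf 1[Z\text{ is accepted}]$. So the probability of acceptance is at least $\E\,\val(\D,q,B)-\frac14\ge\frac14$.

\paragraph{Item 2: One job.} An accepted $z$ has $\hat\mu(z)>0$, so it lies in a set of cost at most $B\le\OPT_\D$.

\paragraph{Item 3: Many jobs.} We may assume $2ue^{-L/128}<1$. Condition on $q$ and $B$. Let $Z_1,\dots,Z_u$ be the fresh jobs with the options drawn for them, accepted or not. For the analysis, extend them to $u':=\max\{u,Lb\}$ i.i.d.\ samples from $\D\otimes q$.

For $i\le u$, let $\bar\mu_i$ be the average of $\phi(Z_i;Z_A)$ over all $(b-1)$-subsets $A$ of $[u']\setminus\{i\}$. Given $Z_i$, both $\bar\mu_i$ and $\hat\mu(Z_i)$ have mean $\mu(Z_i)$. For $b=1$ they are equal to it. For $b>1$ we have $\lfloor(u'-1)/(b-1)\rfloor\ge L$, and $\hat\mu(Z_i)$ is an average of $L$ i.i.d.\ terms. So Lemma~\ref{lem:conc}(a) gives
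\[\Pr\big[\bar\mu_i\le\mu(Z_i)-\tfrac1{16}\big]\le e^{-L/128},\qquad
\Pr\big[\hat\mu(Z_i)\ge\mu(Z_i)+\tfrac1{16}\big]\le e^{-L/128}.\]
Hence, with probability at least $1-2ue^{-L/128}$, every accepted $i\le u$ has $\bar\mu_i\ge1/8$.

Fix such an outcome. Pick a uniformly random $b$-subset of $[u']$, and apply the selector to the corresponding batch. This yields a random set $I\subseteq[u']$ with $f(Z_I)\le B$ and
\[\Pr[i\in I]=\frac b{u'}\,\bar\mu_i\ge\frac b{8u'}\qquad\text{for every accepted }i\le u.\]
If $f$ is fractionally subadditive, the accepted assignments therefore cost at most $8(u'/b)B$. In general, take $\lceil8Lu'/b\rceil$ independent copies of $I$. They miss some accepted index with probability at most $ue^{-L}<1$. So a cover by that many sets exists, and the cost is at most $\lceil8Lu'/b\rceil B$. Since $u'/b\le L+4uM/(s+M)$, Theorem~\ref{thm:filter} follows. \qed

\section{Fractional Load Balancing}

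We now prove Theorem~\ref{thm:frac}. Job $j$ has load vectors $v_{j1},\dots,v_{jK}$, and a distribution $y_j$ on $[K]$ adds the load $\sum_ky_{jk}v_{jk}$. Optima and cheapest options are now fractional. Identical jobs are told apart by random names, as in Appendix~\ref{app:norm}, and repeated draws of one job count once in the load.

We only need a new filter, in which a maximum-entropy solution takes the place of the posterior. Redefine $M:=L+2176\kappa$. The case $s<M$ and the choice of $b$ are as before.

\paragraph{The filter.} Let $t:=128\kappa b$, and let $B$ be the optimum of $16t$ samples. Call a tuple $T$ of jobs \emph{feasible} if $\OPT(T)\le B$. In that case let $y^T$ be the unique maximizer of $\sum_iH(y_{T_i})$ among solutions for $T$ of cost at most $B$. Otherwise let $y^T:=0$, with entropy $0$.

Choose $r$ uniformly from $\{0,b,\dots,t-b\}$, and let $P$ consist of $r$ further samples. For a job $j$ and a tuple $T$ of $b-1$ jobs, define
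\[q_{jk}:=y^{(P,j)}_{jk},\qquad\phi_k(j;T):=\min\big\{1,\ y^{(P,j,T)}_{jk}/q_{jk}\big\},\]
with $\phi_k:=0$ if $q_{jk}=0$. Let $\hat\mu_k(j)$ be the average of $\phi_k(j;T_l)$ over $L$ tuples $T_l$ of further samples. In all we use at most $Mb\le s$ samples.

Option $k$ is \emph{good} for $j$ if $\hat\mu_k(j)\ge1/4$. The filter accepts $j$ if its good options have total $q_j$-mass at least $1/4$. It then uses $q_j$ conditioned on these options, so each gets weight at most $4q_{jk}$.

\paragraph{Progress.} If $Q^*$ maximizes entropy on a convex set of distributions, then $\KL(Q\|Q^*)\le H(Q^*)-H(Q)$ for every $Q$ in the set~\cite{Csi75}. Apply this to the joint law of a uniform position of $T$ and its option. If $T'$ is feasible and extends $T$, then $y^{T'}$ restricts to a solution for $T$, so
\[\mathbf 1[T'\text{ feasible}]\sum_{i\le|T|}\KL\big(y^{T'}_{T_i}\,\|\,y^T_{T_i}\big)\le\sum_{i\le|T|}\big(H(y^T_{T_i})-H(y^{T'}_{T_i})\big).\]
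This also holds for infeasible $T'$, reading the left side as $0$.

For i.i.d.\ jobs $X_1,X_2,\dots$, let $h(i):=\E\,H\big(y_{X_1}^{(X_1,\dots,X_i)}\big)\in[0,\kappa]$. By the display and symmetry, $h$ is non-increasing. Moreover, for fresh $j$ and $T$,
\[\E\Big[\mathbf 1[(P,j,T)\text{ feasible}]\;\KL\big(y_j^{(P,j,T)}\,\|\,q_j\big)\Big]\le\E_r\big[h(r+1)-h(r+b)\big]\le\frac1{128}.\]
As in~\eqref{eq:budget}, $(P,j,T)$ is feasible with probability at least $15/16$. When it is, $\sum_kq_{jk}\phi_k(j;T)$ is one minus the total variation distance between $y_j^{(P,j,T)}$ and $q_j$. Pinsker's inequality thus gives $\E\sum_kq_{jk}\hat\mu_k(j)\ge7/8$. The good options then have expected mass at least $5/8$, and $j$ is accepted with probability at least $3/8$.

\paragraph{Cost.} The average of the solutions $y^{(P,j,T_l)}$ costs at most $B$ and gives each good option of $j$ weight at least $q_{jk}/4$. So one accepted job costs at most $16B$.

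For $u$ fresh jobs, extend them to $X_1,\dots,X_{u'}$ as in Section~\ref{sec:cover}, and apply the two tail bounds there to each $\phi_k$. With probability at least $1-2uKe^{-L/128}$, for every $i\le u$ and every good option $k$ of $X_i$, the average of $\phi_k(X_i;X_A)$ over the $(b-1)$-subsets $A\not\ni i$ is at least $1/8$. Now average $y^{(P,X_A)}$ over all $b$-subsets $A\subseteq[u']$, extending each solution by zero. The result costs at most $B$ and gives each of these options weight at least $\frac b{8u'}q_{X_ik}$. So the accepted jobs cost at most $32(u'/b)B$.

We have obtained Theorem~\ref{thm:filter} with $\lambda=1$, a factor $16$ in Item 2, and a factor $K$ in the failure probability. With $p=1$ and $L:=\lceil768\ln(2NK)\rceil$, the analysis of Section~\ref{sec:main} gives the ratio $O(L^2M\log n)=O(\log^4(nK))$. The universe need not be finite, and $\sigma$ is evaluated only on arriving jobs. Each pass through the cascade solves $O(L^2)$ convex programs. This proves Theorem~\ref{thm:frac}. \qed

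\appendix
\section{Proof of Theorem~\ref{thm:norm}}\label{app:norm}

\paragraph{Convex costs.} Under the assumptions of part (b), $\psi^{1/p}$ is subadditive. Indeed, let $a>\psi(u)^{1/p}$, $a'>\psi(v)^{1/p}$ and $\theta:=a/(a+a')$. By convexity and bounded growth,
\[\psi(u+v)\le\theta\,\psi\Big(\frac u\theta\Big)+(1-\theta)\,\psi\Big(\frac v{1-\theta}\Big)\le\theta^{1-p}a^p+(1-\theta)^{1-p}(a')^p=(a+a')^p.\]
So we use the cost $f(A):=\psi\big(\sum_{(j,k)\in A}v_{jk}\big)^{1/p}$, where $v_{jk}$ is the $k$th option of job $j$. Rounding every positive entry up to a power of $2$ makes the universe countable and changes $f$ by a factor of at most $2$.

Different jobs may have identical options. To make them distinct, for each $N$ the algorithm draws a uniformly random permutation $\pi$ of $[2N]$. It attaches the name $\pi(i)$ to the $i$th job for $i\le N$, and the name $\pi(N+i)$ to the $i$th job of each group. The first $2N$ jobs, named by $\pi$, are distinct and exchangeable. Since Section~\ref{sec:conclude} bounds each group separately, its argument applies to the named jobs.

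This proves part (b). For a norm, it gives the ratio $O(\log^3n\,(\log n+\log^2K))$.

\paragraph{Removing the dependence on $n$.} For part (a), rescale the coordinates so that $\|e_i\|=1$. Then $\|x\|_\infty\le\|x\|\le\|x\|_1$, and non-negative vectors satisfy $\sum_j\|v_j\|\le m\|\sum_jv_j\|$.

The \emph{size} of job $j$ is $a_j:=\min_k\|v_{jk}\|$. We have $a_j\le\OPT$ and $\sum_ja_j\le m\,\OPT$. Jobs of size $0$ are served for free, and we ignore them. Call an option of $j$ \emph{modest} if its norm is at most $ma_j$. In an optimal solution $(v_j^*)$, replacing each option that is not modest by the cheapest one adds at most $\sum_j\|v_j^*\|/m\le\OPT$. So every subset of the jobs has a modest solution of cost at most $2\,\OPT$.

Class $i\in\mathbb Z$ consists of the jobs with size in $[m^i,m^{i+1})$. The first $m^7$ jobs of each class go to a separate copy of the algorithm above. Given the set of these jobs, their order is uniform, and their optimum is at most $\min\{\OPT,m^{i+8}\}$. Only classes with $m^i\le\OPT$ occur, so these optima add up to at most $10\,\OPT$. The copies therefore have total expected cost $O(\log^3m\,(\log m+\log^2K))\cdot\OPT$.

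Call a job \emph{tiny} if $a_j\le\OPT/m^5$. A class with more than $m^7$ jobs has $m^{i+7}\le m\,\OPT$, so all remaining jobs are tiny. We serve them with the rule of~\cite{KRTV14}: the job in position $t$ gets the option $w_t$ that it has in a cheapest modest solution for the first $t$ jobs. This solution is chosen regardless of their order, with identical jobs permuted at random.

Define $w_t$ for every position. Let $\xi_t:=w_t$ if the $t$th job is tiny, and $\xi_t:=0$ otherwise. By monotonicity it suffices to bound $\E\|\sum_t\xi_t\|$. Let $\bar\xi_t$ be the expectation of $\xi_t$ given the jobs and the vectors $w_{t'}$ in positions $t'>t$. Under this conditioning, the $t$th job is uniform in the set $S_t$ of the first $t$ jobs. Hence
\[\E\|\bar\xi_t\|\le\frac1t\,\E\min\Big\{2\,\OPT,\ m\sum_{j\in S_t}a_j\Big\}\le\min\Big\{\frac2t,\frac{m^2}n\Big\}\OPT,\]
and these bounds add up to $O(\log m)\cdot\OPT$. The vectors $\xi_t-\bar\xi_t$ are martingale differences in reverse time, so
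\[\E\Big\|\sum_t(\xi_t-\bar\xi_t)\Big\|_2^2\le\sum_t\E\|\xi_t\|_2^2\le\sum_{j\text{ tiny}}m(ma_j)^2\le\frac{\OPT^2}m.\]
Since $\|x\|\le\sqrt m\|x\|_2$, they contribute at most $\OPT$ in expectation. This proves part (a). \qed

\section{Lower Bounds}\label{app:lower}

\paragraph{Adversarial order.} Index the coordinates by the nodes of a complete binary tree of depth $n$. Let $\|x\|$ be the maximum of $\sum_{v\in A}|x_v|$ over antichains $A$. Each internal node is a job, whose two options are the unit vectors of its children.

Present the internal nodes of a uniformly random root-to-leaf path, from the top down. Choosing the children on the path costs $1$. An online algorithm picks the child off the path with probability $1/2$ at each step, and these children form an antichain. Its expected cost is thus at least $n/2$.

\paragraph{Dependence on $K$.} We use a set cover instance; see~\cite{GKL21} for lower bounds of this kind. The jobs are pairs $(i,x)\in[n]^2$, and the options of $(i,x)$ are the $K=n^{n-1}$ strings $y\in[n]^n$ with $y_i=x$. The cost is the number of distinct strings used, which is a sum of $\ell_\infty$-norms.

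Draw $y^*\in[n]^n$ uniformly and present the jobs $(i,y_i^*)$ in random order, so that $\OPT=1$. If the algorithm has used $d$ strings, the next job forces a new one with probability at least $1-d/n$. Its expected cost is therefore at least
\[n\big(1-(1-1/n)^n\big)=\Omega(n)=\Omega(\log K/\log\log K).\]

\end{document}
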